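\documentclass[letterpaper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Vect}{Vect}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\colim}{colim}
\DeclareMathOperator{\St}{St}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SH}{\mathrm{SH}}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\sE}{\mathscr{E}}
\newcommand{\sF}{\mathscr{F}}
\newcommand{\sG}{\mathscr{G}}
\newcommand{\sM}{\mathscr{M}}
\newcommand{\sX}{\mathscr{X}}
\newcommand{\bA}{\mathbb{A}}
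\newcommand{\bD}{\mathbb{D}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\Ainf}{\mathbb{A}_{\inf}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\title{Untilting Vector Bundles on Affinoid Perfectoid Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $R$ be a perfectoid algebra over a perfectoid field. We extend the untilting isomorphism $\Pic R^\flat\cong\Pic R$ to a natural bijection between isomorphism classes of finite projective modules of every rank, compatible with sums and tensor operations. The key step is to prove that finite projective modules over $R\la t_1,\dots,t_m\ra$ are extended from $R$. We also show that untilting does not extend to rank two on nonaffinoid spaces, and that $\Pic X^\flat\to\lim\Pic X$ can have a kernel when $\Gamma(X,\sO_X)$ is not perfectoid.
\end{abstract}

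\section{Introduction}
A perfectoid space $X$ and its tilt $X^\flat$ have the same points and the same \'etale site \cite{Sch12}, but different structure sheaves, so one may ask how their vector bundles compare. In rank one, Dorfsman-Hopkins \cite{DH} constructed a map
\[\theta:\Pic X^\flat\longrightarrow\lim\Pic X,\]
with the limit taken along $p$-th powers, and proved that it is bijective whenever $\Gamma(X,\sO_X)$ is perfectoid. Combining this with a result of Bhatt and Scholze \cite[\S9]{BS22}, he deduced that the first component $\theta_0:\Pic R^\flat\to\Pic R$ is an isomorphism for every perfectoid algebra $R$ over a perfectoid field. Our aim is to prove this comparison in all ranks.

The construction in rank one uses the multiplicative map $\sharp:\sO_{X^\flat}\to\sO_X$. As $\sharp$ is not additive, it does not carry matrix cocycles to cocycles. We use instead the ring homomorphisms $\sO^\flat\leftarrow\Ainf\to\sO$, and show that the induced maps
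\[B\GL_n(\sO^\flat)\longleftarrow B\GL_n(\Ainf)\longrightarrow B\GL_n(\sO)\]
become equivalences once the perfectoid unit disc is contracted. This compares bundles up to homotopy. Most of the work lies in showing that homotopic bundles on an affinoid perfectoid space are isomorphic, which is the subject of Section \ref{discSection}. Write $\Vect_n(A)$ for the set of isomorphism classes of finite projective $A$-modules of rank $n$, and fix a perfectoid field $K$ of any characteristic.

\begin{Proposition}\label{BQ}
If $R$ is a perfectoid $K$-algebra, then for all $m$ and $n$ base change gives bijections
\[\Vect_n(R)\cong\Vect_n(R\la s_1,\dots,s_m\ra)\cong\Vect_n(R\la s_1^{1/p^\infty},\dots,s_m^{1/p^\infty}\ra).\]
\end{Proposition}

The comparison up to homotopy is carried out in Section \ref{untiltSection}, and gives the main result.

\begin{Theorem}\label{main}
Let $R$ be a perfectoid $K$-algebra. For every $n$ there is a bijection
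\[\Vect_n(R^\flat)\xrightarrow{\ \sim\ }\Vect_n(R),\qquad E\mapsto E^\sharp,\]
which is natural in $R$ and equals $\theta_0$ for $n=1$. These bijections commute with the operation on modules induced by any homomorphism $\GL_{n_1}\times\dots\times\GL_{n_r}\to\GL_n$ over $\bZ$. In particular they preserve free modules, direct sums, tensor products, duals, and exterior and symmetric powers.
\end{Theorem}

No finiteness hypothesis is placed on $R$, and the rank need not lie in a stable range. So the unstable properties of projective modules are invariant under tilting.

\begin{Corollary}\label{corMain}
A finite projective $R^\flat$-module $E$ is free, is stably free, is indecomposable, has a free summand of rank $r$, or is generated by $r$ elements, if and only if the same holds for $E^\sharp$.
\end{Corollary}

In Section \ref{consequences} we show that untilting has no extension to rank two on general perfectoid spaces, even on those with $\Gamma(X,\sO_X)=K$ (Example \ref{rankTwo}). Thus the restriction to affinoids in Theorem \ref{main} cannot be replaced by the hypothesis of \cite{DH}. We also show that this hypothesis cannot be removed in rank one (Example \ref{kernel}). We do not know whether Theorem \ref{main} holds for perfectoid Tate rings that contain no perfectoid field.

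We close with related work. Heuer \cite{Heu} studies line bundles on perfectoid spaces through their special fibers, and Antieau, Mathew and Morrow \cite{AMM22} prove polynomial homotopy invariance for the $p$-adic $K$-theory of perfectoid algebras over perfectoid valuation rings. For $R=K$, the first bijection of Proposition \ref{BQ} is due to L\"utkebohmert \cite{Lut77}. The corresponding statement for smooth affinoid algebras is false already in rank one. Kerz, Saito and Tamme \cite{KST} proposed a version in which the disc is allowed to shrink and proved it in rank one, using finite \'etale maps to polydiscs as we do. Our passage to higher rank rests on a theorem of Asok, Bachmann and Hopkins \cite{ABH}. The deduction of a homotopy classification from homotopy invariance follows Schlichting \cite{Schl17} and Asok, Hoyois and Wendt \cite{AHW17}, whose method was brought to rigid spaces by Sigloch \cite{Sig}. The idea of comparing the two characteristics after contracting the disc comes from Vezzani's tilting equivalence for motives \cite{Vez19}.

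\section{Projective Modules over Relative Tate Algebras}\label{discSection}
Fix a pseudouniformizer $\varpi=(\varpi^\flat)^\sharp$ of $K$ dividing $p$, and put $T_d=K\la x_1,\dots,x_d\ra$. All our Banach algebras are uniform and carry the spectral norm. A \emph{bundle} over a ring is a finite projective module of constant positive rank. If $\sE$ is a bundle over $P\la t\ra$ and $a$ is a power bounded element of a Banach $P$-algebra, then $\sE(a)$ denotes the base change along $t\mapsto a$. We use the same notation for cohomology classes and for several variables.

The \emph{completed colimit} of a filtered system of Banach algebras is the completion of the colimit for the limit seminorm. It commutes with $P\mapsto P\la t\ra$. A completed colimit of perfectoid $K$-algebras is their colimit in the category of perfectoid $K$-algebras, so it commutes with tilting.

\begin{Lemma}\label{approx}
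(1) If $A$ is the completed colimit of $(A_i)$, then $\colim\Vect_n(A_i)\cong\Vect_n(A)$.

(2) Every bundle over $P\la t_1,\dots,t_m\ra$ is isomorphic to $\sE(ct_1,\dots,ct_m)$ for some bundle $\sE$ over the same ring and some $c\in K$ with $0<|c|<1$.
\end{Lemma}
\begin{proof}
Part (1) is \cite[Corollary 5.4.42]{GR03}, applied to the ring $\colim A_i^\circ$, which is henselian along $\varpi$. For (2), note that $P\la t_1,\dots,t_m\ra$ is the completed colimit of the algebras $P\la ct_1,\dots,ct_m\ra$ as $|c|$ increases to $1$.
\end{proof}

By part (2), it is enough to prove that a bundle becomes constant after an arbitrarily slight shrinking of the disc. The following notion will control the amount of shrinking.

\begin{Definition}
Let $c\in K^\circ$. An affinoid algebra $A$ is \emph{$c$-\'etale of dimension $d$} if there is a finite \'etale map $T_d\to A$ whose diagonal idempotent $e\in A\otimes_{T_d}A$ satisfies $ce=\sum_{i=1}^r a_i\otimes b_i$ for some $a_i,b_i\in A^\circ$.
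\end{Definition}

In this case $A\la s_1,\dots,s_m\ra$ is $c$-\'etale of dimension $d+m$. The next two lemmas approximate perfectoid algebras by such algebras. The first uses a form of Noether normalization due to Kedlaya \cite{Ked05} and Achinger \cite{Ach17}.

\begin{Lemma}\label{finiteEtale}
Every perfectoid $K$-algebra $R$ is a completed colimit of perfectoid algebras, each of which is finite \'etale over $K\la y_1^{1/p^\infty},\dots,y_d^{1/p^\infty}\ra$ for some $d$.
\end{Lemma}
\begin{proof}
Tilting preserves finite \'etale maps \cite[Theorem 7.9]{Sch12}, so we may assume that $K$ has characteristic $p$, and that $R\ne0$. Consider pairs consisting of a finite set $S\subset R^\circ$ and a finite set $\Phi$ of polynomials $f\in K[x_s:s\in S]$ with $f(S)\in R^\circ$. Let $A_{S,\Phi}$ be the algebra of the Weierstrass domain $\{|f|\le1:f\in\Phi\}$ in the unit polydisc. These algebras form a filtered system whose colimit surjects onto $R$. Polynomials are dense in each of them, and if $\|f(S)\|\le|c|$ with $c\in K^*$ then $f/c$ becomes power bounded at a later stage. As $|K^*|$ is dense in $\mathbb{R}_{>0}$, the completed colimit is $R$. Since $R$ is perfect, it is also the completed colimit of the completed perfections of the $A_{S,\Phi}$.

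Let $A=A_{S,\Phi}$, with coordinates $x_1,\dots,x_d$, and choose a Noether normalization $K\la g_1,\dots,g_d\ra\to A$. A map of affinoid algebras is finite if and only if its reduction is integral \cite[6.3.5, Theorem 1]{BGR84}. So in the reduction $\widetilde A$ each $x_i$ is integral over $\widetilde K[g_1,\dots,g_d]$. Hence there is an $N_0$ with
\[|x_i|\le\max(1,|g_1|,\dots,|g_d|)^{N_0}\]
for all $i$ and every valuation on $\widetilde A$ that is trivial on $\widetilde K$. Let $N>N_0$ be a multiple of $p$, and put $y_i=x_i+g_i^N$. If such a valuation has $\max_i|g_i|=|g_j|>1$, then $|y_j|>1$. By the valuative criterion, the $g_i$ are integral over $\widetilde K[y_1,\dots,y_d]$. Thus $K\la y\ra\to A$ is finite, and it is \'etale because $dy_i=dx_i$. The completed perfection of $A$ is therefore $A\otimes_{K\la y\ra}K\la y^{1/p^\infty}\ra$.
\end{proof}

\begin{Lemma}\label{finiteLevel}
Let $R$ be finite \'etale over $B=K\la y_1^{1/p^\infty},\dots,y_d^{1/p^\infty}\ra$. Then $R$ is the completed colimit of a sequence $(A_k)$ such that, for each $c\in K$ with $|c|<1$, the algebra $A_k$ is $c$-\'etale of dimension $d$ for all large $k$.
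\end{Lemma}
\begin{proof}
Put $B_k=K\la y^{1/p^k}\ra\cong T_d$. By \cite[Lemma 7.5]{Sch12}, after renaming the variables we have $R=A_0\otimes_{B_0}B$ with $A_0$ finite \'etale over $B_0$. Put $A_k=A_0\otimes_{B_0}B_k$. The union of the $A_k$ is dense in $R$. The inclusions are isometric, because spectral norms are determined by characteristic polynomials.

By almost purity \cite[Theorem 7.9]{Sch12}, we have $ce=\sum a_i\otimes b_i$ in $R\otimes_BR$ with $a_i,b_i\in R^\circ$. Approximate these by $a_i',b_i'\in A_k^\circ$, and put $\rho=ce-\sum a_i'\otimes b_i'\in A_k\otimes_{B_k}A_k$. The projective $B_0$-module $A_0\otimes_{B_0}A_0$ is generated by finitely many pure tensors $m_j$ of power bounded elements. Choose linear forms $\lambda_j$ on it with $\sum\lambda_j(\cdot)m_j=\mathrm{id}$. They extend to continuous $B$-linear forms on $R\otimes_BR$, so $\lambda_j(\rho)\in B_k^\circ$ once the approximation is close enough. Then $ce=\sum a_i'\otimes b_i'+\sum\lambda_j(\rho)m_j$ has the required form.
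\end{proof}

We now recall what we need from motivic homotopy theory over the perfect field $K$. By Popescu's theorem, a regular noetherian $K$-algebra $A$ is a filtered colimit of smooth $K$-algebras $A_\lambda$. For a motivic space $\sX$ over $K$ we put $\sX(A)=\colim\sX(\Spec A_\lambda)$.
\begin{itemize}
\item[(a)] For the motivic space $B\GL_n$ we have $\pi_0B\GL_n(A)=\Vect_n(A)$. This is the representability theorem of Morel, in the form \cite[Theorem 5.2.3]{AHW17}.
\item[(b)] If $\sX$ is $r$-connected and $\dim A\le r$, then $\sX(A)$ is connected. Indeed, $\sX(A)$ is the space of sections of an $r$-connected Nisnevich sheaf on $\Spec A$, and this topos has homotopy dimension at most $\dim A$.
\item[(c)] Let $\sM\in\SH(K)$ be a $\bP^1$-spectrum, and put $H(S)=[\mathbf 1_S,\sM_S]_{\SH(S)}$ for a $K$-scheme $S$. This functor is $\bA^1$-invariant and commutes with filtered colimits of rings (continuity), so $H(A)=\pi_0(\Omega^\infty\sM)(A)$. It has transfers along finite \'etale maps. They commute with base change, are additive over disjoint unions, and are the identity for the identity map. See \cite[Appendix C]{Hoy14}, \cite{CD19} and \cite{EHKSY21}.
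\end{itemize}

\begin{Lemma}\label{polydisc}
If $\Omega^\infty\sM$ is connected, then $H(T_d)=0$ for all $d$.
\end{Lemma}
\begin{proof}
By (b), $H$ vanishes on fields. So we may assume $d\geq1$, and any $\alpha\in H(T_d)$ vanishes over $T_d[1/h]$ for some $h\neq0$. After an automorphism of $T_d$, we may take $h$ to be a Weierstrass polynomial in $Q=T_{d-1}[x_d]$. Then $Q/h=T_d/h$. Let $i:Z\to\Spec Q$ be this closed subscheme. The class $\alpha$ lifts to the group $H_Z(T_d)$ of classes with support in $V(h)$.

The map $Q\to T_d$ is regular, since $Q$ is excellent \cite{Kie69} and the map induces isomorphisms of completed local rings at the maximal ideals of $T_d$. By Popescu's theorem, $T_d=\colim Q_\lambda$ with $Q_\lambda$ smooth over $Q$. Put $Z_\lambda=\Spec Q_\lambda/h$, so that $\lim Z_\lambda=Z$. Continuity and smooth base change give
\[H_Z(T_d)=\colim H_{Z_\lambda}(Q_\lambda)=\colim\,[\mathbf 1_{Z_\lambda},(i^!\sM_Q)|_{Z_\lambda}]=[\mathbf 1_Z,i^!\sM_Q]=H_Z(Q).\]
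Thus $\alpha$ comes from a class on $\bA^1_S$ supported on $Z$, where $S=\Spec T_{d-1}$. Since $Z$ is finite over $S$, this class extends to a class on $\bP^1_S$ that vanishes on the section $\infty$. By $\bA^1$-invariance on $\bP^1_S\setminus0$ it vanishes on the section $1$, and hence on $\bA^1_S$.
\end{proof}

\begin{Lemma}\label{transfer}
Suppose that $\Omega^\infty\sM$ is connected and that $A$ is $c$-\'etale. If $\alpha\in H(A\la t\ra)$ satisfies $\alpha(0)=0$, then $\alpha(ct)=0$.
\end{Lemma}
\begin{proof}
Write $ce=\sum_{i=1}^r a_i\otimes b_i$ as in the definition, and let $u=(u_1,\dots,u_r)$ be variables. The transfer of $\alpha(\sum b_iu_i)\in H(A\la u\ra)$ along $T_d\la u\ra\to A\la u\ra$ is zero by Lemma \ref{polydisc}. We base change this identity along the $T_d$-algebra map $T_d\la u\ra\to A\la t\ra$ given by $u_i\mapsto a_it$. The finite \'etale algebra becomes
\[(A\otimes_{T_d}A)\la t\ra=A\la t\ra\times A'\la t\ra,\]
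where the first factor is the diagonal. The element $\sum b_iu_i$ becomes $cet=(ct,0)$. So our class becomes $(\alpha(ct),0)$, whose transfer is $\alpha(ct)$.
\end{proof}

To pass from cohomology classes to bundles we use the following theorem. For a motivic sphere $S^{a,b}$, the class $O(S^{a,b})$ of pointed motivic spaces is generated by the spaces $S^{a,b}\wedge U_+$, with $U$ smooth, under colimits and cofiber extensions.

\begin{Theorem}[Asok--Bachmann--Hopkins]\label{tower}
Let $\sX\in O(S^{2,2})$ be a pointed simply connected motivic space over a perfect field. There is a tower $\cdots\to\sX_2\to\sX_1=\sX$ with fiber sequences
\[\sX_{i+1}\longrightarrow\sX_i\longrightarrow\Omega^\infty\sM_i,\]
in which each $\sM_i$ is a $\bP^1$-spectrum, each $\Omega^\infty\sM_i$ is connected, and the connectivity of $\sX_i$ tends to infinity.
\end{Theorem}

This is the refined Whitehead tower of \cite[Construction 4.1.10 and Amplification 4.1.12]{ABH}. It is also obtained by taking the fibers of the maps from $\sX$ to the stages of the refined Postnikov tower stated in \cite[Proposition 2.14]{Mat}.

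\begin{Lemma}\label{shrink}
Given $n$ and $d$, there is an integer $\nu\ge1$ with the following property. If $A$ is $c$-\'etale of dimension $d$ and $\sF$ is a bundle of rank $n$ over $A\la t\ra$ with $\sF(0)$ free, then $\sF(c^\nu t)$ is free.
\end{Lemma}
\begin{proof}
The space $B\SL_1$ is a point. For $j\ge2$ we have $B\SL_{j-1}\simeq(\bA^j\setminus0)/\SL_j$, so the cofiber of $B\SL_{j-1}\to B\SL_j$ is the realization of the simplicial object $S^{2j,j}\wedge(\SL_j^\bullet)_+$. By induction $B\SL_n\in O(S^{4,2})$. In particular, $B\SL_n$ is simply connected and lies in $O(S^{2,2})$. Apply Theorem \ref{tower} to it, and extend the tower by $\sX_0=B\GL_n$, using the fiber sequence
\[B\SL_n\longrightarrow B\GL_n\longrightarrow B\mathbb{G}_m=\Omega^\infty\Sigma^{2,1}H\bZ.\]
Choose $\nu\geq1$ so that $\sX_\nu$ is $(d+1)$-connected.

For a pointed motivic space $\sX$, let $N\sX$ be the fiber of the map $\sX(A\la t\ra)\to\sX(A)$ given by $t\mapsto0$. The functor $N$ preserves fiber sequences, and $t\mapsto ct$ defines a natural endomorphism $[c]$ of it. Evaluation at $0$ has a section, so $\pi_0N\Omega^\infty\sM_i$ is the group of classes $\alpha$ with $\alpha(0)=0$. By Lemma \ref{transfer}, $[c]$ kills this group. Hence for each $x\in\pi_0N\sX_i$, the element $[c]x$ lifts to $\pi_0N\sX_{i+1}$.

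By (a), the class of $\sF$ lifts to $\pi_0N\sX_0$. So the class of $\sF(c^\nu t)$ comes from $\pi_0\sX_\nu(A\la t\ra)$, which is a point by (b).
\end{proof}

This settles the case of a free central fiber.

\begin{Proposition}\label{freeFiber}
Let $R$ be a perfectoid $K$-algebra and $P=R\la s_1,\dots,s_m\ra$. If $\sF$ is a bundle over $P\la t\ra$ and $\sF(0)$ is free, then $\sF$ is free.
\end{Proposition}
\begin{proof}
By Lemma \ref{approx} we have $\sF\cong\sF'(c_0t)$ with $0<|c_0|<1$. By Lemmas \ref{approx} and \ref{finiteEtale}, both $\sF'$ and the freeness of $\sF'(0)$ descend to a stage of the colimit, so we may assume that $R$ is as in Lemma \ref{finiteLevel}. Let $\nu$ be given by Lemma \ref{shrink} for the rank of $\sF$ and dimension $d+m$. Choose $c\in K$ with $|c_0|\le|c|^\nu<1$. For large $k$ the algebra $A_k\la s\ra$ is $c$-\'etale, and $\sF'$ descends to a bundle over $A_k\la s,t\ra$ that is free at $t=0$. So $\sF'(c^\nu t)$ is free, and hence so is $\sF'(c_0t)$.
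\end{proof}

For a general central fiber we argue by partitions of unity, in the spirit of Quillen patching \cite{Qui76}. It matters that the exponent of $\chi$ in the next lemma does not depend on the order of the poles of a trivialization.

\begin{Lemma}\label{patch}
Let $P$ be as in Proposition \ref{freeFiber}, let $\sE$ be a bundle over $P\la t\ra$, and put $E=\sE(0)$. If $\chi\in P^\circ$ and $E[1/\chi]$ is free, then $\sE(a\chi^2)\cong E$ for all $a\in P^\circ$.
\end{Lemma}
\begin{proof}
Let $n$ be the rank. Clearing denominators gives maps $\iota:P^n\to E$ and $\iota':E\to P^n$ whose composites in both orders are $\chi^N$, for some $N$. By Proposition \ref{freeFiber} in rank one, we can identify $\det\sE$ with $\det E\otimes_PP\la t\ra$, by an isomorphism that is the identity at $t=0$. Lift the identity of $E$ to a map $\tau:E\otimes_PP\la t\ra\to\sE$, and put $h=\det\tau\in1+tP\la t\ra$. We may assume that
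\[h\equiv1\pmod{t^{N+1}}.\]
Indeed, if $h\equiv1+\lambda t^j\pmod{t^{j+1}}$, then we choose an endomorphism $b$ of $E$ of trace $\lambda$ and replace $\tau$ by $\tau\circ(1-t^jb)$.

The Zariski open sets $U=D(h(\chi t))$ and $V=D(\chi)$ cover $\Spec P\la t\ra$. Glue $\sO_U^n$ and $\sE(\chi t)|_V$ along the isomorphism $\tau(\chi t)\circ\iota$ over $U\cap V$. Since $U$ contains $\{t=0\}$, the resulting bundle is free at $t=0$, and so it is free by Proposition \ref{freeFiber}. A basis consists of a matrix $\gamma\in\GL_n(\sO(U))$ and an isomorphism $\beta:\sO_V^n\to\sE(\chi t)|_V$ such that
\begin{equation}\label{glue}
\beta=\tau(\chi t)\circ\iota\circ\gamma\qquad\text{on }U\cap V.
\end{equation}

We next normalize this basis. By (\ref{glue}), the units $h(\chi t)\det\gamma$ on $U$ and $\det\beta/\det\iota$ on $V$ glue to a unit of $P\la t\ra$. Dividing one basis vector by this unit makes $\det\gamma\equiv1\pmod{t^{N+1}}$. The image of $\gamma$ in $\SL_n(P[t]/t^{N+1})$ is $\gamma(0)$ times a matrix congruent to $1$ modulo a nilpotent ideal. The latter is a product of elementary matrices, so this image lifts to $\SL_n(P[t])$. Changing the basis once more, we may assume that $\gamma\equiv1\pmod{t^{N+1}}$.

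Now substitute $t=a\chi$, and mark the results with a subscript $1$. We get a cover $U_1\cup V_1$ of $\Spec P$, and $\gamma_1=1+\chi^{N+1}\mu$ for a matrix $\mu$ over $U_1$. The endomorphism $\sigma=1+\chi\,\iota\mu\iota'$ of $E|_{U_1}$ equals $\iota\gamma_1\iota^{-1}$ where $\chi$ is invertible, and is the identity modulo $\chi$. So it is an automorphism. By (\ref{glue}), the isomorphisms $\tau(a\chi^2)\circ\sigma$ on $U_1$ and $\beta_1\circ\iota^{-1}$ on $V_1$ glue to an isomorphism $E\cong\sE(a\chi^2)$.
\end{proof}

In characteristic $p$, extracting $p$-power roots produces partitions of unity of norm close to $1$. To do the same in general we enlarge $R$. Let $R_{\ge j}$ be the perfectoid algebra of bounded sequences $(r_k)_{k\ge j}$ in $R$, and let $R_\infty$ be the completed colimit of the $R_{\ge j}$. Thus $R_\infty$ is the perfectoid $R$-algebra of bounded sequences modulo null sequences.

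\begin{Lemma}\label{partition}
Let $E$ be a bundle over $R$, and let $c\in K$ with $|c|<1$. There are finitely many $a_i,\chi_i\in R_\infty^\circ$ such that $c=\sum a_i\chi_i^2$ and each $E\otimes_RR_\infty[1/\chi_i]$ is free.
\end{Lemma}
\begin{proof}
We first show that for each $f\in R^\circ$ there is a $g\in R_\infty^{\flat\circ}$ with
\begin{equation}\label{radical}
(g^\sharp)^2\in fR_\infty\qquad\text{and}\qquad f^2\in g^\sharp R_\infty.
\end{equation}
Let $X=\Spa(R,R^\circ)$ and $k\ge1$. By \cite[Corollary 6.7]{Sch12} there is a $g_k\in R^{\flat\circ}$ with $\max(|f|,|\varpi|^{k+1})=\max(|g_k^\sharp|,|\varpi|^{k+1})$ on $X$. Then $|g_k^\sharp|=|f|$ on $U=\{|f|\ge|\varpi|^k\}$, and $|g_k^\sharp|\le|\varpi|^k$ on $V=\{|f|\le|\varpi|^k\}$. The function $u=(g_k^\sharp)^2/f$ lies in $\sO^+(U)$, and its restriction lies in $\varpi^k\sO^+(U\cap V)$. Since $\varpi$ kills $H^1(X,\sO^+)$ \cite[Theorem 6.3]{Sch12}, on $U\cap V$ we have $u=u'+u''$ with $u'\in\varpi^{k-1}\sO^+(U)$ and $u''\in\varpi^{k-1}\sO^+(V)$. The functions $u-u'$ and $u''$ glue to an element $w_k\in R^\circ$ with
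\[\|(g_k^\sharp)^2-fw_k\|\le|\varpi|^{k-1}.\]
So $g=(g_k)_k$ satisfies the first half of (\ref{radical}). The second half follows in the same way from $u=f^2/g_k^\sharp$.

Choose $f_1,\dots,f_r\in R^\circ$ that generate the unit ideal of $R$ and have $E[1/f_i]$ free. Let $g_1,\dots,g_r$ now denote the corresponding elements of $R_\infty^{\flat\circ}$. By (\ref{radical}), the modules $E\otimes R_\infty[1/g_i^\sharp]$ are free and the $g_i^\sharp$ have no common zero on the adic spectrum of $R_\infty$. Hence the $g_i$ generate the unit ideal of $R_\infty^\flat$, and we can write $\sum b_ig_i^2=(\varpi^\flat)^M$ with $b_i\in R_\infty^{\flat\circ}$. For a power $q>M$ of $p$, put $\chi_i=(g_i^{1/q})^\sharp$. Since $\sharp$ is additive modulo $\varpi$, we have
\[\sum(b_i^{1/q})^\sharp\chi_i^2\equiv\varpi^{M/q}\pmod{\varpi R_\infty^\circ}.\]
The left side is therefore $\varpi^{M/q}$ times a unit of $R_\infty^\circ$. It divides $c$ when $q$ is large.
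\end{proof}

\begin{proof}[Proof of Proposition \ref{BQ}]
Injectivity follows by evaluating at $s=0$, and the second bijection follows from the first by Lemma \ref{approx}. So let $\sG$ be a bundle over $R\la s\ra=R\la s_1,\dots,s_m\ra$, and put $E=\sG(0)$. We must show that $\sG\cong E\otimes_RR\la s\ra$.

Write $\sG\cong\sG'(cs)$ with $|c|<1$, and write $c=\sum_{i=1}^r a_i\chi_i^2$ as in Lemma \ref{partition}. Put $P=R_\infty\la s\ra$, and consider the bundle $\sE=\sG'(ts)$ over $P\la t\ra$. Let $c_j=\sum_{i\le j}a_i\chi_i^2$, so that $c_0=0$ and $\sE(c_0)\cong E\otimes P$. If $\sE(c_{j-1})\cong E\otimes P$, then Lemma \ref{patch} applied to $\sE(c_{j-1}+t)$ gives $\sE(c_j)\cong E\otimes P$. By induction, $\sG\otimes P\cong\sE(c)\cong E\otimes P$.

By Lemma \ref{approx}, the bundles $\sG$ and $E$ already become isomorphic over $R_{\ge j}\la s\ra$ for some $j$. Projection to the $j$-th term is a retraction of this ring onto $R\la s\ra$, and it gives the required isomorphism.
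\end{proof}

\section{Untilting Vector Bundles}\label{untiltSection}
Let $\mathcal C$ be the category of affinoid perfectoid spaces $\Spa(R,R^+)$ over $\Spa(K,K^\circ)$, with the topology of finite covers by rational subsets. As usual, we bound cardinalities by an uncountable strong limit cardinal. Tilting identifies $\mathcal C$ with the corresponding site over $K^\flat$ \cite[Theorems 5.2 and 6.3]{Sch12}. So $\mathcal C$ carries the presheaves of rings $\sO$, $\sO^+$, $\sO^\flat$, $\sO^{\flat+}$ and $\Ainf=W(\sO^{\flat+})$. Reduction modulo $p$ and Fontaine's map give ring homomorphisms
\begin{equation}\label{rings}
\sO^\flat\longleftarrow\sO^{\flat+}\longleftarrow\Ainf\longrightarrow\sO^+\longrightarrow\sO.
\end{equation}
The presheaf $\sO^{\flat+}$ is represented by the perfectoid unit disc $\bD$, which is therefore a ring object of $\mathcal C$.

\begin{Definition}
A presheaf of spaces $F$ on $\mathcal C$ is \emph{local} if it is a sheaf and $F(X)\to F(X\times\bD)$ is an equivalence for all $X$. We write $L$ for the left adjoint to the inclusion of local presheaves, and call a map a \emph{weak equivalence} if $L$ inverts it.
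\end{Definition}

Weak equivalences are stable under colimits. They are also stable under finite products, because $F(X\times-)$ is local whenever $F$ is. A presheaf whose identity is joined to a constant map by a chain of $\bD$-homotopies is weakly equivalent to a point. For a presheaf of groups $G$, we write $BG=|G^\bullet|$ for its classifying presheaf.

\begin{Lemma}\label{zigzag}
Each map in (\ref{rings}) induces a weak equivalence on $B\GL_n$.
\end{Lemma}
\begin{proof}
It suffices to treat the two maps on the right, since the other two are the same maps for the field $K^\flat$.

Fontaine's map $W(R^{\flat+})\to R^+$ is surjective, and its kernel $I$ lies in the Jacobson radical. Hence $\GL_n(\Ainf)\to\GL_n(\sO^+)$ is a surjection of presheaves with kernel $\Gamma=1+M_n(I)$. The homotopy $(t,1+a)\mapsto1+[t]a$, where $t\in\sO^{\flat+}$, contracts $\Gamma$. As $\GL_n(\sO^+)=|\GL_n(\Ainf)\times\Gamma^\bullet|$, the surjection is a weak equivalence. The same then holds for its powers, and so for classifying presheaves.

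For $\sO^+\to\sO$ we use the Grassmannian model of Morel and Voevodsky \cite[\S4]{MV99}. For $\Lambda=\sO^+$ or $\sO$, let $\St(\Lambda)$ be the presheaf of matrices over $\Lambda$ with $n$ columns and countably many rows, almost all zero, whose $n\times n$ minors generate the unit ideal. Let $\sigma$ shift the rows down by $n$, and let $v_0$ be the identity matrix followed by zero rows. The homotopies
\[(t,v)\mapsto(1-t^\sharp)v+t^\sharp\sigma v,\qquad(t,v)\mapsto(1-t^\sharp)\sigma v+t^\sharp v_0\]
take values in $\St(\Lambda)$, since the columns remain independent over every residue field. They contract $\St(\Lambda)$. The group $\GL_n(\Lambda)$ acts freely, so we get a weak equivalence
\[\St(\Lambda)/\GL_n(\Lambda)=|\St(\Lambda)\times\GL_n(\Lambda)^\bullet|\longrightarrow B\GL_n(\Lambda).\]
It remains to see that $\St(\sO^+)/\GL_n(\sO^+)\to\St(\sO)/\GL_n(\sO)$ becomes an isomorphism after sheafification. It is injective because elements of $\St(\sO^+)$ have left inverses over $\sO^+$. Given $v\in\St(\sO)(X)$, cover $X$ by the rational subsets on which a given minor has the largest absolute value. On such a subset, multiply $v$ by the inverse of the corresponding square submatrix. By Cramer's rule the result lies in $\St(\sO^+)$.
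\end{proof}

Proposition \ref{BQ} lets us compute the localization, by the method of \cite{Schl17} and \cite{AHW17}.

\begin{Lemma}\label{represent}
For $X=\Spa(R,R^+)$ in $\mathcal C$ there are natural bijections
\[\Vect_n(R)\cong\pi_0(LB\GL_n(\sO))(X),\qquad\Vect_n(R^\flat)\cong\pi_0(LB\GL_n(\sO^\flat))(X).\]
\end{Lemma}
\begin{proof}
The second statement is the first one over $K^\flat$. Let $\mathbf V(X)$ be the groupoid of bundles of rank $n$ over $R$. These are the same as vector bundles on $X$ \cite[Theorem 2.7.7]{KL15}, so $\mathbf V$ is the sheafification of $B\GL_n(\sO)$.

The ring object $\bD$ gives a cosimplicial object $\Delta^m=\{t_0+\dots+t_m=1\}\subset\bD^{m+1}$, with $\Delta^m\cong\bD^m$. Put $F(X)=|\mathbf V(X\times\Delta^\bullet)|$. By the usual properties of the singular construction \cite[\S2.3]{MV99}, the map $\mathbf V\to F$ is a weak equivalence and $F(X)\simeq F(X\times\bD)$. Proposition \ref{BQ} says that the simplicial set $\pi_0\mathbf V(X\times\Delta^\bullet)$ is constant with value $\Vect_n(R)$. Hence $\pi_0F(X)=\Vect_n(R)$, and it remains to show that $F$ is a sheaf.

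Consider a simple Laurent cover $U=\{|f|\le1\}$, $V=\{|f|\ge1\}$ of $X$. We have
\[\mathbf V(X\times\Delta^\bullet)\simeq\mathbf V(U\times\Delta^\bullet)\times_{\mathbf V((U\cap V)\times\Delta^\bullet)}\mathbf V(V\times\Delta^\bullet).\]
Geometric realization preserves a cartesian square of simplicial spaces when their simplicial sets of components are constant \cite[\S4.2]{AHW17}. So $F$ satisfies descent for this cover. Also, $F(\emptyset)$ is contractible. Simple Laurent covers are stable under base change, and by Tate's reduction they generate the topology, together with the empty cover of $\emptyset$ \cite[\S2.4]{KL15}. Descent for such a generating class implies the sheaf condition \cite[Appendix C]{Hoy14}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{zigzag} we have equivalences
\[LB\GL_n(\sO^\flat)\xleftarrow{\ \sim\ }LB\GL_n(\Ainf)\xrightarrow{\ \sim\ }LB\GL_n(\sO).\]
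The composite is the unique map under $B\GL_n(\Ainf)$, so it does not depend on the cardinal bound. Evaluating on $\Spa(R,R^\circ)$ and applying Lemma \ref{represent} gives the natural bijection $E\mapsto E^\sharp$.

A homomorphism $\prod\GL_{n_i}\to\GL_n$ over $\bZ$ induces maps of classifying presheaves that commute with all the ring homomorphisms in (\ref{rings}). After sheafification these are the corresponding operations on bundles. As $L$ preserves finite products, the operations commute with $E\mapsto E^\sharp$.

Finally, let $n=1$. The Teichm\"uller map $\GL_1(\sO^{\flat+})\to\GL_1(\Ainf)$ is a section of reduction modulo $p$, and its composite with Fontaine's map is $\sharp$. So our equivalence is induced by $\sharp:B\GL_1(\sO^{\flat+})\to B\GL_1(\sO^+)$, and hence also by $\sharp:B\GL_1(\sO^\flat)\to B\GL_1(\sO)$. This last map is the one that defines $\theta_0$.
\end{proof}

\section{Consequences and Examples}\label{consequences}
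\subsection{Projective Modules and Frobenius}
\begin{proof}[Proof of Corollary \ref{corMain}]
Tilting matches the idempotents of $R$ and $R^\flat$. So the bijections of Theorem \ref{main} extend to modules of locally constant rank. They give an isomorphism between the monoids of isomorphism classes of finite projective modules under direct sum, which sends $R^\flat$ to $R$. Each listed property can be read off from this monoid and this element. For example, $E$ is generated by $r$ elements exactly when it is a summand of the free module of rank $r$.
\end{proof}

The unique $p$-divisibility of $\Pic R$, proved in \cite[\S9]{BS22}, was not used above. It is the rank one case of the following statement.

\begin{Corollary}
For perfectoid $K$-algebras $R$ there are natural permutations $\psi$ of the sets $\Vect_n(R)$ that commute with direct sums and tensor operations, and send each line bundle to its $p$-th power.
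\end{Corollary}
\begin{proof}
Base change along the Frobenius automorphism $\varphi$ of $R^\flat$ has these properties. Put $\psi(E^\sharp)=(\varphi^*E)^\sharp$.
\end{proof}

\subsection{Rank Two Bundles on Nonaffinoid Spaces}
In the remaining examples $K=\mathbb{C}_p$.

\begin{Example}\label{rankTwo}
Consider the quasicompact perfectoid spaces $X$ over $K$ with $\Gamma(X,\sO_X)=K$. We claim that there is no family of maps $u:\Vect_2(X^\flat)\to\Vect_2(X)$, natural in such $X$, that sends each sum of line bundles $L_1\oplus L_2$ to $\theta_0L_1\oplus\theta_0L_2$.

Let $k=\overline{\mathbb F}_p\subset K^{\flat\circ}$. For a connected smooth projective $k$-variety $Z_0$, let $Z$ be the untilt of the generic fiber of the completion of $Z_{0,\mathrm{perf}}\otimes_kK^{\flat\circ}$. An affine open $\Spec B\subset Z_0$ gives an affinoid open of $Z$ whose power bounded functions reduce modulo $\varpi$ to $B_{\mathrm{perf}}\otimes_kK^\circ/\varpi$. So the power bounded global functions on $Z$, taken modulo $\varpi$, embed in
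\[\Gamma(Z_{0,\mathrm{perf}},\sO)\otimes_kK^\circ/\varpi=K^\circ/\varpi.\]
It follows that $\Gamma(Z,\sO_Z)=K$.

Let $q\ge7$ be a power of $p$, let $G=\SL_2(\mathbb F_q)$, and let $D\cong\mathbb F_q^*$ be its diagonal subgroup. A nontrivial representation of $G$ in characteristic $0$ has dimension at least $(q-1)/2>2$. By Serre \cite{Ser58}, $G$ acts freely on some connected smooth projective $k$-variety $Y_0$. The construction above gives finite \'etale maps $Y\to Y/D\to Y/G$ between spaces in our class.

The standard representation of $G$ defines a bundle $E$ on $(Y/G)^\flat$ that is trivial on $Y^\flat$. If $u$ exists, then $u(E)$ is trivial on $Y$. It therefore comes from a representation $G\to\GL_2(K)$, and so it is trivial. On the other hand, the pullback of $E$ to $(Y/D)^\flat$ is the sum of the line bundles attached to two nontrivial characters of $D$. The map $\theta_0$ takes them to the line bundles attached to the Teichm\"uller lifts of these characters. Those have no nonzero sections, because $\Gamma(Y,\sO_Y)=K$. This is a contradiction.
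\end{Example}

\subsection{Line Bundles in the Kernel of $\theta$}
In \cite{DH} the kernel of $\theta$ is identified with $\mathbf R^1\lim\Gamma(X,\sO_X^*)$. Our last example shows that it can be nonzero.

\begin{Example}\label{kernel}
Let $Y$ be the product of the perfectoid circle $\{|T|=1\}$ and the perfectoid multiplicative group with coordinate $z$. Functions on $Y$ and on $Y^\flat$ have unique expansions $\sum c_{a,b}T^az^b$ with $a,b\in\bZ[1/p]$. Let $\varepsilon=(1,\zeta_p,\zeta_{p^2},\dots)\in K^\flat$, and let $\gamma$ be the automorphism of $Y^\flat$ given by
\[T\mapsto\varepsilon T,\qquad z\mapsto\varpi^\flat z.\]
It acts on $Y$ by untilting. As it multiplies $|z|$ by $|\varpi|$, the quotient $X=Y/\gamma^{\bZ}$ is a quasicompact perfectoid space. The monomial $T^az^b$ is an eigenvector of $\gamma$, with eigenvalue $\varepsilon^a(\varpi^\flat)^b$ on $Y^\flat$ and $(\varepsilon^a)^\sharp\varpi^b$ on $Y$. In particular $\Gamma(X,\sO_X)=K\la T^{\pm1}\ra$, which is not perfectoid.

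For a nonzero constant $w$, let $L(w)$ be the line bundle on $X$ or $X^\flat$ whose sections are the functions with $\gamma^*f=wf$. Comparing coefficients shows that $L(w)$ is trivial exactly when $w$ is one of the eigenvalues above. For $\lambda\in\mathbb Q_p$, the bundle $L(\varepsilon^\lambda)$ on $X^\flat$ is therefore trivial only if $\lambda\in\bZ[1/p]$.

The $j$-th component of $\theta(L(\varepsilon^\lambda))$ is $L((\varepsilon^{\lambda/p^j})^\sharp)$. The constant here is a $p$-power root of unity, so it equals $(\varepsilon^a)^\sharp$ for some $a\in\bZ[1/p]$. Thus every component is trivial, and $\ker\theta$ contains the uncountable group $\mathbb Q_p/\bZ[1/p]$.
\end{Example}

\end{document}
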